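\documentclass[reqno,11pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\thick}{M_{\mathrm{thick}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}

\title{Tubes, diameter and eigenvalues in negative curvature without pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass[2020]{53C20, 53C23, 58J50}

\begin{abstract}
We study closed $n$-manifolds with sectional curvature in $[-1,0)$. In 1978, Gromov proved that their diameter is at most linear in their volume $V$ when $n\ge8$, and he obtained a cubic bound for $4\le n\le7$. We prove the linear bound for every $n\ge4$, which is the full range of dimensions where it can hold. In the same range, Schoen's inequality $\lambda_1\ge c/V^2$ holds with a constant that depends on the dimension alone. Both exponents are optimal, and both results extend to nonpositively curved manifolds with isolated flats of codimension at least three.

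The main step bounds the diameter of a Margulis tube linearly by the volume of a shell around it. Its proof rests on the simple connectivity of the lifted shell and on rounding real chains to integral ones. A Dirichlet inequality on the tube then leads to the eigenvalue bound.
\end{abstract}
\maketitle

\section{Introduction}

Given a closed connected Riemannian manifold $M$ of dimension $n$ and volume $V$, let
\[0=\lambda_0<\lambda_1\le\lambda_2\le\cdots\]
be the eigenvalues of its Laplacian, and let
\[h(M)=\inf\left\{\frac{\vol_{n-1}(\partial\Omega)}{\vol(\Omega)}:\ \Omega\subset M\text{ a smooth domain},\ 0<\vol(\Omega)\le\frac V2\right\}\]
be its Cheeger constant. We are interested in manifolds whose sectional curvature satisfies $-1\le K<0$. The lower bound only fixes the scale, and we do not keep $K$ away from zero. Our aim is to determine how $V$ controls $\diam(M)$, $h(M)$ and $\lambda_1(M)$ in this class.

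The question goes back to Gromov \cite{Gro78}, who proved that
\begin{equation}\label{eq:gromov}
\diam(M)\le C(n)V\quad\text{if } n\ge8,\qquad\qquad \diam(M)\le C(n)V^3\quad\text{if }4\le n\le7.
\end{equation}
His finiteness theorem for negatively curved manifolds of bounded volume follows from these inequalities. Cyclic covers show that a linear bound cannot be improved, and in dimensions two and three the volume gives no bound at all. In dimensions four to seven, a linear bound was available with a constant that also depends on a negative upper bound for $K$ \cite{Gro78}. As far as we know, it has remained open whether this dependence can be removed; see \cite{Scu21} for a recent account in which the restriction $n\ge8$ still appears.

The difficulty lies entirely in the Margulis tubes, which may be long and carry little volume. These tubes have been studied by many authors. Buser, Colbois and Dodziuk \cite{BCD93} described their shape in variable curvature. Reznikov \cite{Rez95} bounded the injectivity radius of a hyperbolic manifold of dimension $n\ge4$ in terms of its volume, and Cooper, Long and Tillmann \cite{CLT15} proved a linear diameter bound for strictly convex projective manifolds with $n\ge4$. The topology of the boundary of a tube, which changes between dimensions three and four, is exploited by Bader, Gelander and Sauer \cite{BGS20} to bound torsion in homology. Abert, Bergeron, Biringer and Gelander \cite{ABBG23} use it in a compactness argument to show that tubes with short cores have large volume in pinched curvature.

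We prove a linear estimate for tubes which needs no pinching and allows the core to be a flat. To state it, let $X$ be a Hadamard $n$-manifold with $-1\le K\le0$, and let $F\subset X$ be a flat of dimension $k\ge1$. Let $L\cong\Z^k$ be a group of isometries of $X$ that preserves $F$ and acts on it as a lattice of translations. We put $N=X/L$ and
\[u=2\inj_N,\qquad T(a)=\{x\in N: u(x)<a\}.\]
When $k=1$, the set $T(a)$ is a Margulis tube about the closed geodesic $F/L$.

\begin{theorem}[Tube theorem]\label{thm:tube}
Let $0<\mu\le1$, and assume that $T(\mu)$ is bounded and $T(\mu/4)$ is nonempty. If $k\le n-3$, then
\[\diam T(\mu/2)\le C_1(n,\mu)\,\vol\big(T(\mu)\setminus T(\mu/5)\big).\]
\end{theorem}

The linear rate is attained in dimension four (Example \ref{ex:sharp}). The statement fails for $k=n-2$ in every dimension (Example \ref{ex:codim}).

We call a closed $n$-manifold with $-1\le K\le0$ \emph{admissible} if every nontrivial element of its fundamental group lies in exactly one maximal virtually abelian subgroup, and all these subgroups have rank at most $n-3$. A closed manifold with $-1\le K<0$ and $n\ge4$ is admissible, the subgroups in question being the cyclic stabilizers of axes. So is a closed manifold with $-1\le K\le0$ whose universal cover has isolated flats in the sense of Hruska and Kleiner \cite{HrK05}, provided that every flat has codimension at least three. Our main result closes the gap in \eqref{eq:gromov}.

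\begin{theorem}\label{thm:diam}
Let $M$ be a closed manifold of dimension $n\ge4$ with $-1\le K<0$ or, more generally, an admissible $n$-manifold. Let $V$ be its volume. Then
\[\diam(M)\le C_2(n)\,V,\]
where $C_2(n)$ depends only on $n$.
\end{theorem}

It follows that $\inj(M)\ge e^{-C(n)V}$, and that admissible $n$-manifolds of bounded volume fall into finitely many diffeomorphism types; see Remark \ref{rem:finite}.

We turn to the spectrum. Schoen \cite{Sch82} proved that $\lambda_1(M)\ge c(n,\kappa)V^{-2}$ when $-1\le K\le-\kappa^2$ and $n\ge3$. Buser, Colbois and Dodziuk \cite[Theorem 3.1]{BCD93} obtained a lower bound in terms of $n$ and $V$ alone for $n\ge4$, and showed that there is none for $n\le3$. The tube theorem gives such a bound with the optimal power of $V$.

\begin{theorem}\label{thm:gap}
Let $M$ be as in Theorem \ref{thm:diam}. Then
\[h(M)\ge\frac{C_3(n)}{V}\qquad\text{and}\qquad\lambda_1(M)\ge\frac{C_3(n)^2}{4V^2},\]
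where $C_3(n)>0$ depends only on $n$.
\end{theorem}

When $K<0$ and $n\ge8$, Gromov's inequality can replace the tube theorem in the proof. The cases we claim as new are therefore $4\le n\le7$ and the extension to manifolds with flats. Example \ref{ex:covers} shows that the powers of $V$ in Theorems \ref{thm:diam} and \ref{thm:gap} are optimal in every dimension.

Our passage from the tube theorem to the eigenvalue bound follows the second step of the scheme that Basmajian, Brisson, Hassannezhad and M\'etras \cite{BBHM23} devised for the Steklov problem, building on work of Dodziuk and Randol \cite{DR86}. They first tie the width of a tube to the volume of a hypersurface, by lifting to the universal cover and projecting onto the totally geodesic core. They then use a Dirichlet problem on the tube to exclude small eigenvalues. The tube theorem resembles their first step, with the core a closed geodesic or a flat, and with a hypersurface that encloses it. However, the estimate in \cite{BBHM23} bounds the width from below and we must bound it from above.

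Gromov obtained his upper bound from the rotational part of the holonomy along the core. We do not use the holonomy. Instead, we show that the lifted hypersurface maps to $\R^k$ with fibers whose diameter is at most linear in the volume of the shell. Such a hypersurface cannot link the core from far away. The statement about fibers is akin to Burago's theorem on periodic metrics \cite{Bur92}, with an error term linear in the volume. It is proved by rounding real chains, a device familiar from quantitative topology; see for example \cite{CDMW18}. The linking argument is the usual comparison between filling radius and width \cite{Gro83}.

Section \ref{sec:prelim} collects what we need about tubes and the thick-thin decomposition. The tube theorem is proved in Section \ref{sec:tube}, and Theorems \ref{thm:diam} and \ref{thm:gap} are derived from it in Section \ref{sec:bounds}. Section \ref{sec:examples} contains the examples.

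\section{Preliminaries and Background}\label{sec:prelim}

All ambient manifolds below are complete and connected, and satisfy $-1\le K\le0$. We write $d$ for the distance and $B(x,s)$ for an open ball. Our references for nonpositive curvature are \cite{BGS85,BH99}.

By volume comparison, an embedded ball of radius $s$ has at least the Euclidean volume, and any ball of radius $s\le1$ has volume at most $c(n)s^n$. This has the following standard consequence.

\begin{lemma}\label{lem:net}
Let $0<\epsilon\le1/100$, and let $Y$ be a nonempty bounded connected set on which the injectivity radius exceeds $3\epsilon$. Let $P$ be a maximal $\epsilon$-separated subset of $Y$, and call two distinct points of $P$ adjacent if their distance is less than $2\epsilon$.
\begin{itemize}
\item[(a)] The balls $B(p,\epsilon)$, $p\in P$, cover $Y$, the adjacency graph is connected, and $\diam Y\le2\epsilon\,\#P$.
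\item[(b)] $\#P$ is at most $c(n)\epsilon^{-n}$ times the volume of the $\epsilon/2$-neighborhood of $Y$.
\item[(c)] A ball of radius $3\epsilon$ contains at most $b=b(n)$ points of $P$.
\end{itemize}
\end{lemma}

\begin{proof}
The balls cover $Y$ by maximality, and the rest of (a) follows because $Y$ is connected. The balls $B(p,\epsilon/2)$ are disjoint and embedded, which gives (b) and (c).
\end{proof}

Let $X$, $F$, $L$ and $\mu$ satisfy the hypotheses of Theorem \ref{thm:tube}. A tilde denotes the full preimage in $X$ of a subset of $N$, and we identify functions on $N$ with $L$-invariant functions on $X$. Thus
\[u(x)=\min_{g\in L\setminus\{1\}}d(x,gx),\]
and $u$ is $2$-Lipschitz. Let $\pi:X\to F$ be the nearest point projection. It is $1$-Lipschitz and commutes with $L$. Hence each convex function $x\mapsto d(x,gx)$ attains its minimum at every point of $F$. It follows that $u$ is nondecreasing along the rays normal to $F$, and that it takes its minimum value, which is less than $\mu/4$, on all of $F$.

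Let $\nu\cong\R^k\times\mathbb S^{n-k-1}$ be the unit normal bundle of $F$. The map $(v,s)\mapsto\exp(sv)$ is a diffeomorphism from $\nu\times(0,\infty)$ onto $X\setminus F$. By a \emph{radial graph} we mean a compact set $\Sigma\subset N$ with
\[\tilde\Sigma=\{\exp(\rho(v)v):v\in\nu\}\]
for some continuous $L$-invariant function $\rho:\nu\to(0,\infty)$. For $\mu/4\le a<a'\le\mu$, we define the \emph{shell}
\[S(a,a')=\{x\in N:a<u(x)<a'\}.\]

\begin{lemma}\label{lem:shell}
Every shell $S(a,a')$ contains a radial graph. For any such graph $\Sigma$, both $\tilde S(a,a')$ and $X\setminus F$ deformation retract onto $\tilde\Sigma$. In particular, $\tilde S(a,a')$ is connected and simply connected.
\end{lemma}

\begin{proof}
Along a normal ray, $u$ is continuous and nondecreasing and starts below $a$. It reaches $\mu$ because $T(\mu)$ is bounded. So $J_v=\{s:a<u(\exp(sv))<a'\}$ is a nonempty interval. A number in $J_v$ lies in $J_w$ for all $w$ near $v$. A partition of unity on $\nu/L$ therefore yields a continuous $L$-invariant function $\rho$ with $\rho(v)\in J_v$. The retractions are given by sliding along the rays. Finally, $\tilde\Sigma\cong\R^k\times\mathbb S^{n-k-1}$ and $n-k-1\ge2$.
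\end{proof}

Now let $M=X/\Gamma$ be admissible. We recall three facts from \cite[Chapter II.7]{BH99}. Virtually solvable subgroups of $\Gamma$ are finitely generated and virtually abelian. Ascending chains of such subgroups stabilize. A virtually abelian subgroup of rank $k$ preserves a $k$-dimensional flat, on which it acts cocompactly.

Let $\mathcal A$ be the set of maximal virtually abelian subgroups of $\Gamma$. If $g$ normalizes $A\in\mathcal A$, then $\langle A,g\rangle$ is virtually solvable, so $g\in A$. We may therefore choose flats $F_A$ as above with $F_{gAg^{-1}}=gF_A$. By Bieberbach's theorems, the subgroup $L_A\lhd A$ acting on $F_A$ by translations is a lattice of index at most $I=I(n)$. Let $u_A$ and $T_A(a)\subset X/L_A$ be the function and the tubes attached to $(X,F_A,L_A)$. The function $u_A$ is $A$-invariant. If $K<0$, then $L_A=A$ is cyclic and $F_A$ is its axis.

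By the Margulis lemma \cite[\S8]{BGS85}, there is $\mu=\mu(n)\in(0,1]$ such that the elements of $\Gamma$ moving a given point by at most $\mu$ generate a virtually nilpotent group. Whenever we deal with $M$, we take this value of $\mu$. We call $A\in\mathcal A$ \emph{short} if $\min u_A<\mu/4$. The \emph{thick part} $\thick$ is the complement in $M$ of the images of the sets $\{u_A\le\mu/4\}$ with $A$ short.

\begin{lemma}\label{lem:thick}
Let $M$ be admissible.
\begin{itemize}
\item[(a)] For each short $A$, the tube $T_A(\mu)$ is bounded, and $U_A=\{u_A<\mu\}/A$ embeds in $M$. There are finitely many sets $U_A$, one for each conjugacy class of short subgroups, and they are disjoint.
\item[(b)] The set $\thick$ is nonempty and connected, and $\inj_M\ge\mu/(8I)$ on it.
\end{itemize}
\end{lemma}

\begin{proof}
Put $Z_A=\{u_A\le\mu\}\subset X$. If $Z_A$ meets $Z_{A'}$, then nontrivial elements of $A$ and $A'$ generate a virtually nilpotent group. This group lies in a member of $\mathcal A$, and admissibility gives $A=A'$. Hence the nonempty sets $Z_A$ are disjoint, and $\Gamma$ permutes them, with $A$ the stabilizer of $Z_A$. They form a locally finite family, since $\Gamma$ is discrete. As $\Gamma$ is cocompact, there are finitely many orbits of them and each $Z_A/A$ is compact. This proves (a).

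By (a), $\thick$ is open. By Lemma \ref{lem:shell}, each $U_A\cap\thick$ is nonempty and connected. A splitting of $\thick$ into two disjoint nonempty open sets would thus extend to a splitting of $M=\thick\cup\bigcup U_A$. So $\thick$ is nonempty and connected. If $x\in X$ lies over $\thick$, then $u_A(x)\ge\mu/4$ for all $A\in\mathcal A$. Every $g\ne1$ has a power $g^j\ne1$ in some $L_A$ with $1\le j\le I$. Therefore $I\,d(x,gx)\ge d(x,g^jx)\ge\mu/4$.
\end{proof}

In particular, we recover the Margulis--Heintze inequality
\begin{equation}\label{eq:lowerV}
V\ge c(n)>0.
\end{equation}

\begin{convention}
The symbols $c_1,c_2,\dots$ stand for positive constants, numbered afresh in each section. They depend only on $n$ and $\mu$ in Section \ref{sec:tube}, and only on $n$ in Section \ref{sec:bounds}. On $\R^k$ we use the supremum norm $|\cdot|$.
\end{convention}

\section{The tube theorem}\label{sec:tube}

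We keep the hypotheses of Theorem \ref{thm:tube} and set
\[W=\vol\big(T(\mu)\setminus T(\mu/5)\big),\qquad S=S(\mu/4,3\mu/4),\qquad\epsilon=\mu/100.\]
We also fix a radial graph $\Sigma\subset S(3\mu/8,5\mu/8)$. Our goal is the inequality $\diam T(\mu/2)\le C_1(n,\mu)W$. It will follow from the next proposition, which says that $\tilde\Sigma$ looks $k$-dimensional at scales larger than $W$.

\begin{proposition}\label{prop:fibers}
There is a continuous surjective map $\psi:\tilde\Sigma\to\R^k$ such that
\[d(x,y)\le c_1\big(|\psi(x)-\psi(y)|+W\big)\qquad\text{for all }x,y\in\tilde\Sigma.\]
\end{proposition}

The map $\psi$ is obtained by integrating a cocycle, which is supplied by a combinatorial lemma.

\begin{lemma}[Rounding lemma]\label{lem:round}
Let $\mathcal K$ be a connected simplicial complex of dimension at most two, with $m$ vertices, each of degree at most $b$. Let $z_1,\dots,z_k$ be integral $1$-cycles whose classes in $H_1(\mathcal K;\R)$ are linearly independent. Then there is a $1$-cocycle $\beta$ with values in $\R^k$ that has the following properties.
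\begin{itemize}
\item[(a)] $|\beta(e)|\le1$ for every edge $e$, and $\beta(z_1),\dots,\beta(z_k)$ is a basis of $\R^k$.
\item[(b)] For every $z\in\Z z_1+\dots+\Z z_k$ and every vertex $p$, some closed edge path based at $p$ is homologous to $z$ over $\Z$ and has at most $k|\beta(z)|+(b^2+2)m$ edges.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\|\cdot\|_1$ be the $\ell^1$-norm on real $1$-chains, and let $H$ be the real span of the $z_i$. The formula
\[\|z\|=\min\{\|z+\partial w\|_1: w\in C_2(\mathcal K;\R)\}\]
defines a norm on $H$. By Auerbach's lemma, $H$ has a basis of unit vectors whose coordinate functionals $\beta_1,\dots,\beta_k$ have norm one. Thus
\[|\beta_i(z)|\le\|z\|\le k\max_j|\beta_j(z)|,\qquad z\in H.\]
Extend each $\beta_i$ to $H\oplus\partial C_2(\mathcal K;\R)$ by letting it vanish on boundaries. The extension has norm at most one with respect to $\|\cdot\|_1$, and the Hahn--Banach theorem extends it to all $1$-chains with the same bound. Then $\beta=(\beta_1,\dots,\beta_k)$ is a cocycle satisfying (a).

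Let $z$ be as in (b), and choose $w$ with $\|z+\partial w\|_1=\|z\|$. Let $\lfloor w\rfloor$ be the integral $2$-chain obtained by rounding each coefficient down. The integral cycle
\[z'=z+\partial\lfloor w\rfloor=(z+\partial w)-\partial(w-\lfloor w\rfloor)\]
is homologous to $z$ over $\Z$. Since $\mathcal K$ has at most $b^2m/3$ triangles,
\[\|z'\|_1\le\|z\|+b^2m\le k|\beta(z)|+b^2m.\]
Regard $z'$ as a directed multigraph with $\|z'\|_1$ edges, and add each edge of a spanning tree of $\mathcal K$ once in each direction. The result is connected and contains every vertex, and its in-degrees equal its out-degrees. It therefore has an Euler circuit based at $p$. This circuit has $\|z'\|_1+2(m-1)$ edges, and its $1$-chain is $z'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fibers}]
We first discretize the shell. Let $P$ be a maximal $\epsilon$-separated subset of $S$, and let $m=\#P$. On $S$ we have $\inj_N>\mu/8>3\epsilon$. Since $u$ is $2$-Lipschitz, the $\epsilon/2$-neighborhood of $S$ lies in $T(\mu)\setminus T(\mu/5)$. Lemma \ref{lem:net} gives
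\begin{equation}\label{eq:m}
1\le m\le c_2W,\qquad\diam S\le2\epsilon m.
\end{equation}
Let $\mathcal K$ be the adjacency graph of $P$, with a triangle filled in for every three pairwise adjacent points. It is connected, and its degrees are at most $b(n)$. Map each edge to the shortest geodesic between its endpoints. The boundary of a triangle then lies in an embedded ball of radius $3\epsilon$, so this map extends to $\mathcal K$ and induces a homomorphism
\[\iota:H_1(\mathcal K;\Z)\to H_1(N;\Z)=L.\]
We also call distinct points of $\tilde P$ adjacent if their distance is less than $2\epsilon$. Edge paths in $\mathcal K$ lift to edge paths in $\tilde P$. Since $L$ is abelian, a closed path whose class is sent to $g$ by $\iota$ lifts to a path from $p$ to $gp$, for every lift $p$ of its base point.

Let $P_0=\{p\in P:d(p,\Sigma)<\epsilon\}$. As $4\epsilon<\mu/8$, we have
\begin{equation}\label{eq:inside}
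B(p,\epsilon)\subset\tilde S\qquad\text{for all }p\in\tilde P_0.
\end{equation}
These balls cover the connected set $\tilde\Sigma$, and each of them meets it. So the adjacency graphs of $\tilde P_0$ and of $P_0$ are connected. Fix $p_0\in\tilde P_0$ and a basis $g_1,\dots,g_k$ of $L$. Join $p_0$ to $g_ip_0$ by an edge path in $\tilde P_0$, and let $z_i$ be the cycle in $\mathcal K$ to which it projects. Then $\iota(z_i)=g_i$, so the $z_i$ are independent in real homology. Let $\beta$ be the cocycle given by Lemma \ref{lem:round}. We write $\beta(p,q)$ for its value on the edge from $p$ to $q$, and put $\beta(p,p)=0$.

Next we integrate $\beta$. Let $\{\varphi_q\}_{q\in P}$ be a smooth partition of unity on $S$ subordinate to the sets $B(q,\epsilon)\cap S$. For $p\in P$, define
\[\psi_p=\sum_q\beta(p,q)\varphi_q\qquad\text{on }B(p,\epsilon)\cap S.\]
Only those $q$ equal or adjacent to $p$ contribute, and $|\psi_p|\le1$. By the cocycle identity, $\psi_p-\psi_{p'}=\beta(p,p')$ wherever both functions are defined. Hence the differentials $d\psi_p$ fit together into a closed $\R^k$-valued $1$-form on $S$. By Lemma \ref{lem:shell}, $\tilde S$ is simply connected, so the lift of this form has a primitive $\psi:\tilde S\to\R^k$. As the lifted form is $L$-invariant, there is a homomorphism $\tau:L\to\R^k$ with
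\[\psi(gx)=\psi(x)+\tau(g).\]

We lift $\psi_p$ and $\beta$ to $X$ without changing notation. For $p\in\tilde P_0$, the inclusion \eqref{eq:inside} shows that $\psi-\psi_p$ is equal to a constant $a_p$ on all of $B(p,\epsilon)$. The balls about adjacent points intersect. Therefore, for adjacent $p,q\in\tilde P_0$ and for $g\in L$,
\begin{equation}\label{eq:ap}
|\psi-a_p|\le1\ \text{ on }B(p,\epsilon),\qquad a_q-a_p=\beta(p,q),\qquad a_{gp}-a_p=\tau(g).
\end{equation}
Summing along the path from $p_0$ to $g_ip_0$ gives $\tau(g_i)=\beta(z_i)$. If $g=g_1^{n_1}\cdots g_k^{n_k}$, then $z=\sum n_iz_i$ satisfies $\iota(z)=g$ and $\beta(z)=\tau(g)$. Lifting the closed path of Lemma \ref{lem:round}(b), we get
\begin{equation}\label{eq:orbit}
d(p,gp)\le2\epsilon\big(k|\tau(g)|+(b^2+2)m\big),\qquad p\in\tilde P,\ g\in L.
\end{equation}

Now let $x,y\in\tilde\Sigma$, and choose $p,q\in\tilde P_0$ with $d(x,p)<\epsilon$ and $d(y,q)<\epsilon$. The images of $q$ and $p$ are joined in $P_0$ by a path with at most $m-1$ edges. Its lift starting at $q$ ends at $gp$ for some $g\in L$. Hence $d(q,gp)\le2\epsilon(m-1)$ and $|a_{gp}-a_q|\le m-1$. By \eqref{eq:ap},
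\[|\tau(g)|\le|a_{gp}-a_q|+|a_q-a_p|\le|\psi(x)-\psi(y)|+m+1.\]
Together with \eqref{eq:orbit} and \eqref{eq:m}, this yields
\[d(x,y)\le2\epsilon m+d(p,gp)\le c_1\big(|\psi(x)-\psi(y)|+W\big).\]

It remains to see that $\psi(\tilde\Sigma)=\R^k$. The vectors $\tau(g_i)$ form a basis of $\R^k$. So there is an affine isomorphism $\bar\tau:F\to\R^k$ with $\bar\tau(gx)=\bar\tau(x)+\tau(g)$. The function $\psi-\bar\tau\circ\pi$ is $L$-invariant, hence bounded on $\tilde\Sigma$. The bundle $\nu$ is trivial, so $\pi:\tilde\Sigma\to F$ has a continuous section $j$. The map $\psi\circ j\circ\bar\tau^{-1}:\R^k\to\R^k$ is continuous and at bounded distance from the identity. By Brouwer's theorem it is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tube}]
Put $D=c_1(1+W)$. We claim that
\begin{equation}\label{eq:link}
d(\tilde\Sigma,F)\le D.
\end{equation}
Triangulate $\R^k$ by simplices of diameter at most one. For each vertex $v$, choose $\sigma(v)\in\tilde\Sigma$ with $\psi(\sigma(v))=v$. Extend $\sigma$ to a continuous map $\R^k\to X$ by geodesic coning, one skeleton at a time, so that every simplex is sent into the convex hull of the images of its vertices.

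Let $\Delta$ be a simplex and $v$ one of its vertices. By Proposition \ref{prop:fibers}, the closed ball of radius $D$ about $\sigma(v)$ contains every $x\in\tilde\Sigma$ with $\psi(x)\in\Delta$. This ball is convex. It therefore contains $\sigma(\Delta)$, and also the geodesic from any such $x$ to $\sigma(\psi(x))$.

If \eqref{eq:link} were false, all these balls would miss $F$. Then $\sigma$ would take values in $X\setminus F$, and the inclusion $\tilde\Sigma\to X\setminus F$ would be homotopic within $X\setminus F$ to $\sigma\circ\psi$. The latter map factors through $\R^k$, so the inclusion would be null-homotopic. But by Lemma \ref{lem:shell} it is a homotopy equivalence, and $\tilde\Sigma\simeq\mathbb S^{n-k-1}$ is not contractible. This proves \eqref{eq:link}.

The function $r=d(\cdot,F)$ descends to a $1$-Lipschitz function on $N$. By \eqref{eq:link} and \eqref{eq:m}, we have $r\le D+2\epsilon m$ on $S$. A point of $T(\mu/2)\setminus S$ satisfies $u\le\mu/4$, so the normal ray through it enters $S$ later on. Such a point is therefore within distance $D+2\epsilon m$ of $S$. Using \eqref{eq:m} once more, we conclude that
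\[\diam T(\mu/2)\le2(D+2\epsilon m)+2\epsilon m\le C_1(n,\mu)W.\qedhere\]
\end{proof}

\begin{remark}
If $k=n-2$, then $\tilde S$ is homotopy equivalent to a circle. The closed form built from $\beta$ may have a nonzero period around this circle, and then $\psi$ does not exist. This is the only point where the proof breaks down for a Margulis tube in dimension three.
\end{remark}

\section{Diameter and eigenvalue bounds}\label{sec:bounds}

In this section $M$ is admissible. Let $\delta=\mu/(100I)$, and let $Q$ be a maximal $\delta$-separated subset of $\thick$. By Lemma \ref{lem:thick}(b), we may apply Lemma \ref{lem:net} to $Q$.

\subsection{Upper bound for $\diam(M)$}

Let $A$ be short. The tube $T_A(\mu)$ covers $U_A$ with degree at most $I$, so its volume is at most $IV$. Theorem \ref{thm:tube} gives
\begin{equation}\label{eq:R}
\diam T_A(\mu/2)\le R:=c_1V.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:diam}]
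By Lemma \ref{lem:net}, we have $\diam\thick\le2\delta\,\#Q\le c_2V$. Any point outside $\thick$ lies in the image of $T_A(\mu/2)$ for some short $A$. This image meets $\thick$ by Lemma \ref{lem:shell}. Its diameter is at most $R$, because the covering $X/L_A\to M$ does not increase distances. Hence $\diam(M)\le c_2V+2R=(c_2+2c_1)V$.
\end{proof}

\begin{remark}\label{rem:finite}
By the inequality of Heintze and Karcher \cite{HK78}, every closed geodesic in a closed $n$-manifold with $K\ge-1$ has length at least $c(n)V/\sinh^{n-1}(\diam M)$. Theorem \ref{thm:diam} and \eqref{eq:lowerV} therefore give $\inj(M)\ge e^{-C(n)V}$. Moreover, closed $n$-manifolds with $|K|\le1$, volume bounded below and diameter bounded above have finitely many diffeomorphism types \cite{Che70b,Pet84}. So Gromov's finiteness theorem extends to admissible manifolds.
\end{remark}

\subsection{Lower bounds for $h(M)$ and $\lambda_1(M)$}

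We start with a Dirichlet inequality on the tubes. It plays the part of the Steklov--Dirichlet estimate in \cite{BBHM23}. There the constant comes from the upper curvature bound, whereas here it comes from \eqref{eq:R}.

\begin{lemma}\label{lem:dir}
Let $A$ be short, and let $f$ be a Lipschitz function with compact support in $\{u_A<\mu/2\}/A\subset M$. Then
\[\int_M|f|\le R\int_M|\nabla f|.\]
\end{lemma}

\begin{proof}
The function $r=d(\cdot,F_A)$ is convex and $A$-invariant, and $r^2$ is smooth. The vector field $\xi=\nabla(r^2/2)$ satisfies $\operatorname{div}\xi=1+r\operatorname{div}\nabla r\ge1$ away from $F_A$, and hence everywhere. Since $T_A(\mu/2)$ contains $F_A/L_A$, inequality \eqref{eq:R} gives $|\xi|=r\le R$ on the support of $f$. Therefore
\[\int_M|f|\le\int_M|f|\operatorname{div}\xi=-\int_M\langle\nabla|f|,\xi\rangle\le R\int_M|\nabla f|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
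Let $f\in C^\infty(M)$ and $E=\int_M|\nabla f|$. We will find $a\in\R$ such that
\begin{equation}\label{eq:poincare}
\int_M|f-a|\le c_3VE.
\end{equation}
Approximating the characteristic function of a domain by smooth functions then gives $h(M)\ge1/(c_3V)$. The eigenvalue bound follows from Cheeger's inequality $\lambda_1\ge h^2/4$ \cite{Che70a}.

We first control the oscillation of $f$ on the thick part. For $q\in Q$, put $E_q=\int_{B(q,3\delta)}|\nabla f|$. By Lemma \ref{lem:net}(c), $\sum_qE_q\le bE$. By Rauch's comparison theorem, $B(q,3\delta)$ is $2$-bi-Lipschitz to a Euclidean ball of the same radius. The Euclidean Poincar\'e inequality thus provides numbers $f_q$ with
\begin{equation}\label{eq:local}
\int_{B(q,3\delta)}|f-f_q|\le c_4E_q.
\end{equation}
If $q$ and $q'$ are adjacent, then $B(q,\delta)\subset B(q',3\delta)$, and so $|f_q-f_{q'}|\le c_5(E_q+E_{q'})$. Fix $q_0\in Q$ and let $a=f_{q_0}$. Any $q$ is joined to $q_0$ by an edge path without repeated vertices. Summing along it, we obtain
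\[|f_q-a|\le t:=2c_5bE\qquad\text{for all }q\in Q.\]

Consider the truncation
\[w=\max\{|f-a|-t,\,0\}.\]
It satisfies $|\nabla w|\le|\nabla f|$ almost everywhere, and $w\le|f-f_q|$ for every $q$. By \eqref{eq:local},
\begin{equation}\label{eq:wthick}
\int_{\thick}w\le c_4bE.
\end{equation}

We now pass to the tubes. For each short $A$, define $\chi_A$ on $U_A$ to be $1$ where $u_A\le3\mu/10$, to be $0$ where $u_A\ge4\mu/10$, and to be affine in $u_A$ in between. Then $|\nabla\chi_A|\le20/\mu$, and $\nabla\chi_A$ is supported in $U_A\cap\thick$. We apply Lemma \ref{lem:dir} to $\chi_Aw$ and sum over the disjoint sets $U_A$. With \eqref{eq:wthick}, this gives
\[\int_{M\setminus\thick}w\le R\left(E+\frac{20}{\mu}\int_{\thick}w\right)\le c_6VE.\]
Finally, $|f-a|\le t+w$, so
\[\int_M|f-a|\le tV+c_4bE+c_6VE.\]
In view of \eqref{eq:lowerV}, this proves \eqref{eq:poincare}.
\end{proof}

\section{Constructing small eigenvalues and long tubes}\label{sec:examples}

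We close with three examples. The first is classical and shows that the powers of $V$ in Theorems \ref{thm:diam} and \ref{thm:gap} cannot be improved.

\begin{example}\label{ex:covers}
By Millson's theorem \cite{Mil76}, in every dimension there is a closed hyperbolic manifold $M$ with a smooth map $\theta:M\to\R/\Z$ that is onto on fundamental groups. Let $M_j$ be the associated cyclic cover of degree $j\ge2$, so that $\vol(M_j)=j\vol(M)$. The map $\theta$ lifts to a surjection $\theta_j:M_j\to\R/j\Z$ with the same Lipschitz constant $\Lambda$. The function $\exp(2\pi i\theta_j/j)$ has mean zero, since a deck transformation multiplies it by $e^{2\pi i/j}$. Using it as a test function, we find
\[\diam(M_j)\ge\frac{j}{2\Lambda},\qquad\frac{h(M_j)^2}{4}\le\lambda_1(M_j)\le\frac{4\pi^2\Lambda^2}{j^2}.\]
\end{example}

In the remaining examples, $\|s\|$ is the distance from $s$ to $\Z$, and $\ell\in(0,1)$ is small. We use two elementary facts. First,
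\begin{equation}\label{eq:bad}
|\sin(\pi j\sqrt2)|\ge2\|j\sqrt2\|\ge\frac1{2j}\qquad\text{for all integers }j\ge1.
\end{equation}
Second, by Dirichlet's theorem there is an integer $j_0$ with
\begin{equation}\label{eq:dirichlet}
1\le j_0\le\ell^{-1/2},\qquad\|j_0\sqrt2\|\le\ell^{1/2}.
\end{equation}
The next example shows that the tube theorem is sharp in dimension four, even if one only asks for the distance from the core to the boundary.

\begin{example}\label{ex:sharp}
Let $X=\HH^2\times\HH^2$ and $L=\langle\gamma\rangle$. Here $\gamma$ translates the first factor by $\ell$ along a geodesic $\alpha$, and rotates the second factor about a point $o$ by the angle $2\pi\sqrt2$. Thus $F=\alpha\times\{o\}$. Let $s$ be the signed distance from $\alpha$ and $t$ the distance from $o$. The displacements $d_1$ and $d_2$ of $\gamma^j$, $j\ge1$, in the two factors satisfy
\[\sinh\frac{d_1}2=\cosh s\,\sinh\frac{j\ell}2,\qquad\sinh\frac{d_2}2=\sinh t\,|\sin(\pi j\sqrt2)|.\]
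At a point of $T(\mu)$, both quantities are less than one for some $j$. By \eqref{eq:bad}, we then have $j\ell\cosh s\le2$ and $\sinh t\le2j$. Hence $|s|\le\log(4/\ell)$ and $\ell\cosh s\sinh t\le4$ on $T(\mu)$. Integrating the volume density $2\pi\ell\cosh s\sinh t\,ds\,dt$ over this region gives
\[\vol T(\mu)\le16\pi\log(4/\ell).\]
On the other hand, \eqref{eq:dirichlet} shows that $\gamma^{j_0}$ moves a point at distance $r$ from $F$ by at most $\ell^{1/2}(\cosh s+2\pi\sinh t)\le8\ell^{1/2}e^r$. So $T(\mu/2)$ contains the open neighborhood of the core of radius
\begin{equation}\label{eq:radius}
\tfrac12\log(1/\ell)-\log(16/\mu).
\end{equation}
As $\ell\to0$, this radius tends to infinity and stays above a fixed multiple of $\vol T(\mu)$.
\end{example}

The last example shows that the restriction on the codimension is necessary.

\begin{example}\label{ex:codim}
Let $n\ge3$, $X=\HH^3\times\R^{n-3}$ and $L=\langle\gamma\rangle\times\Z^{n-3}$, where $\gamma$ is loxodromic with translation length $\ell$ and rotation angle $2\pi\sqrt2$. The flat $F$ is the product of the axis of $\gamma$ with $\R^{n-3}$, so $k=n-2$. Only powers of $\gamma$ can move a point by less than $\mu$. At distance $r$ from $F$, the displacement $d_j$ of $\gamma^j$ satisfies
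\[\sinh^2\frac{d_j}2=\cosh^2r\,\sinh^2\frac{j\ell}2+\sinh^2r\,\sin^2(\pi j\sqrt2).\]
As before, $\ell\cosh r\sinh r\le4$ on $T(\mu)$. The $r$-neighborhood of the core has volume $\pi\ell\sinh^2r$, so $\vol T(\mu)\le4\pi$. Yet $T(\mu/2)$ again contains the neighborhood of radius \eqref{eq:radius}, and its diameter is unbounded as $\ell\to0$.

In dimension three, tubes of bounded volume and unbounded diameter occur in closed manifolds, namely in the hyperbolic Dehn fillings of a fixed cusped manifold \cite{Thu79}. Hence Theorem \ref{thm:diam} fails for $n=3$.
\end{example}

\end{document}
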